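# Sharp well-posedness and the deep- and shallow-water limits for the intermediate long wave equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the intermediate long wave equation is globally well-posed in $H^s(\mathbb R)$ for $-\frac12<s<0$. On both the line and the circle, we prove a priori bounds, equicontinuity and global well-posedness in the larger space $H^{-1/2,\sqrt{\log}}$. The power of the logarithm is optimal: norm inflation occurs for every smaller nonnegative power, in particular in $H^{-1/2}$. We also establish the deep-water limit in all the well-posedness spaces, and the shallow-water limit in $H^s$ for $-\frac12<s<0$.

## 1. Introduction

Let $\mathcal M$ be $\mathbb R$ or $\mathbb T=\mathbb R/\mathbb Z$, and let $D=-i\partial_x$. We study real solutions of
$$\partial_tq=iD^2\coth(hD)\,q-h^{-1}q'-2qq'.\tag{ILW}$$
The case $h=\infty$ means the Benjamin–Ono equation (BO), $\partial_tq=iD|D|q-2qq'$. "Smooth" means $H^\infty(\mathcal M)$. Smooth data give global smooth solutions [ABFS], and these conserve the $L^2$ norm. We write $\Phi^h_t$ for the flow.

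Put $\langle\xi\rangle=1+|\xi|$ and $\hat f(\xi)=\int_{\mathcal M}e^{-ix\xi}f\,dx$. Let $dm$ be $d\xi/2\pi$ on $\mathbb R$, or counting measure on $2\pi\mathbb Z$. Define
$$\|f\|_{H^s}^2=\int\langle\xi\rangle^{2s}|\hat f|^2dm,\qquad \|f\|_{X^\gamma}^2=\int\frac{\log^{2\gamma}(2+|\xi|)}{\langle\xi\rangle}|\hat f|^2dm .$$
Thus $X^0=H^{-1/2}$, and $X:=X^{1/2}$ is the space $H^{-1/2,\sqrt{\log}}$ of [GT]. It contains $H^s$ for every $s>-\frac12$.

We write $f_{>N}$ and $f_{\le N}$ for sharp frequency truncations. A set $Q$ is *equicontinuous* in a space $E$ if it is bounded in $E$ and $\sup_{f\in Q}\|f_{>N}\|_E\to0$ as $N\to\infty$.

### Previous results

The best earlier results known to us are the following.

- **A priori bounds.** Harrop-Griffiths, Killip and Vişan [HKV] proved uniform-in-time bounds and equicontinuity of orbits in $H^s(\mathcal M)$ for $-\frac12<s\le0$, improving [CFLOP].
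- **Well-posedness and the deep-water limit.** On the line, well-posedness is known down to $L^2$ [IS, CLOP], as is convergence to BO as $h\to\infty$ [CLOP]. On the circle, both are known for $s>-\frac12$ [GL]. The deep-water limit in $H^s(\mathbb R)$ for $s>-\frac12$ is predicted in [HKV].
- **Ill-posedness.** ILW is ill-posed for $s<-\frac12$ [CFLOP].
- **The shallow-water limit.** Convergence to KdV is known down to $L^2$ [CLOZ].
- **BO.** This equation is well-posed for $s>-\frac12$ on $\mathbb T$ [GKT] and on $\mathbb R$ [KLV], and ill-posed in $H^{-1/2}(\mathbb T)$ [GKT]. Gérard and Topalov [GT] proved well-posedness in $X(\mathbb T)$ and raised the question for $X(\mathbb R)$.

### New results

All three theorems hold on both $\mathbb R$ and $\mathbb T$. As in [GKT, KLV, GL], rough solutions are defined by continuous extension of the smooth flow.

**Theorem 1.** *Let $E=X^\gamma$ with $\gamma\ge\frac12$, or $E=H^s$ with $-\frac12<s<0$. Let $h_0,T>0$.*

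*(a) If $Q\subset H^\infty$ is equicontinuous in $E$, so is $\{\Phi^h_tq:\ q\in Q,\ t\in\mathbb R,\ h_0\le h\le\infty\}$.*

*(b) The map $(h,q)\mapsto(t\mapsto\Phi_t^hq)$ extends uniquely to a continuous map*
$$(0,\infty]\times E\to C([-T,T];E).$$
*Thus ILW and BO are globally well-posed in $E$, and the deep-water limit holds in $E$.*

*(c) If $-\frac12<s<0$, $\|q_j\|_{H^s}\le R$ and $h_j\in[h_0,\infty]$, then*
$$\sup_{|t|\le T}\|\Phi_t^{h_1}q_1-\Phi_t^{h_2}q_2\|_{H^{-3}}\lesssim_{s,R,h_0,T}\|q_1-q_2\|_{H^s}^{\frac{2s+1}{2s+3}}+\Big|\frac1{h_1}-\frac1{h_2}\Big| .$$

**Theorem 2.** *Fix $h\in(0,\infty]$. For all large $N$ there are $q_N\in H^\infty$ and $|t_N|\le1/N$ such that*
$$\|q_N\|_{X^\gamma}\lesssim_\gamma(\log N)^{\gamma-\frac12}\quad\text{for all }\gamma\ge0,\qquad \|\Phi^h_{t_N}q_N\|_{H^{-1/2}}\gtrsim(\log N)^{\frac12}.$$

So a priori bounds and well-posedness both fail in $X^\gamma$ for $0\le\gamma<\frac12$, including $H^{-1/2}$. In $X$ itself, a merely bounded set of data can have an unbounded set of orbits.

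For the shallow-water limit, set $v(t,x)=h^{-1}q(3t/h,x)$. Then
$$\partial_tv=i\omega_h(D)v-6vv',\qquad \omega_h(\xi)=\tfrac3h\xi^2\coth(h\xi)-\tfrac3{h^2}\xi .\tag{1.1}$$
With $\omega_0(\xi)=\xi^3$, the case $h=0$ is KdV, which is globally well-posed in $H^s(\mathcal M)$ for $s\ge-\frac12$ [CKSTT].

**Theorem 3.** *Let $-\frac12<s<0$, $h_n\to0$, and $v_n^0\to v^0$ in $H^s$. For every $T$, the solutions of (1.1) with depth $h_n$ and data $v_n^0$ converge in $C([-T,T];H^s)$ to the KdV solution with data $v^0$.*

### Method and credit

Theorem 1(a) follows quickly from the conservation law of [HKV]. For parts (b) and (c) we regard ILW as BO with a smooth force, as in [IS, CFLOP, CLOP, GL]. The main new tool is a difference estimate for forced BO, Proposition 5. It uses the Lax pair in the form employed in [KLV], and the commutation with frequency shifts that underlies Gérard's explicit formula [G].

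The idea of deriving ill-posedness from a very negative eigenvalue comes from [GKT]. Theorem 3 uses the diagonal Green's function, following [KV]. A reduction of uniqueness for KdV "Green solutions" to the Gardner equation also appears in [O].

Below, $\|\cdot\|$ is the $L^2$ norm or the $L^2$ operator norm, and inner products are linear in the second entry. By the symmetry $(t,x)\mapsto(-t,-x)$, it suffices to prove Theorems 1 and 3 for $t\ge0$.

## 2. A priori bounds

For $\kappa\ge1$ put
$$[q]_\kappa^2=\int\frac{\log(2+|\xi|/\kappa)}{\kappa+|\xi|}|\hat q|^2dm .$$
This norm decreases in $\kappa$, and for each fixed $\kappa$ it is equivalent to $[q]_1=\|q\|_X$. Since
$$\int\frac{dm(\eta)}{(|\eta|+\kappa)(|\eta+\xi|+\kappa)}\lesssim\frac{\log(2+|\xi|/\kappa)}{\kappa+|\xi|},$$
we have the Hilbert–Schmidt bound
$$\big\|(|D|+\kappa)^{-1/2}q\,(|D|+\kappa)^{-1/2}\big\|_{HS}\lesssim[q]_\kappa .\tag{2.1}$$

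By [HKV, Lemma 2.4 and Proposition 4.1], there are absolute constants $c_0,C_0>0$ such that every smooth solution satisfies
$$\kappa\ge\max(1,1/h),\quad[q(0)]_\kappa\le c_0\quad\Longrightarrow\quad\sup_t\,[q(t)]_\kappa\le C_0[q(0)]_\kappa .\tag{2.2}$$
The case $h=\infty$ follows by the $L^2$ deep-water limit [CLOP].

**Proof of Theorem 1(a).** A bounded set $Q\subset X$ is equicontinuous if and only if $\sup_Q[q]_\kappa\to0$ as $\kappa\to\infty$. This follows from the inequalities
$$[q]_\kappa\le[q_{\le N}]_\kappa+\|q_{>N}\|_X,\qquad\|q_{>\kappa^2}\|_X\le2[q]_\kappa .$$
So (2.2) proves the case $E=X$.

For the other spaces, every bounded subset of $E$ is equicontinuous in $X$. Let $d\nu=\kappa^{2s}d\kappa$ if $E=H^s$, and $d\nu=(\log\kappa)^{2\gamma-2}d\kappa/\kappa$ if $E=X^\gamma$ with $\gamma>\frac12$. Splitting the $\kappa$ integral at $|\xi|$ gives
$$\|q\|_E^2\simeq\int_2^\infty[q]_\kappa^2\,d\nu .$$
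For all large $K$, (2.2) therefore yields
$$\|q(t)_{>N}\|_E^2\lesssim\nu([2,K])\,\|q(t)_{>N}\|_X^2+\int_K^\infty[q(0)]_\kappa^2\,d\nu,$$
with a constant independent of $K$. The same inequality holds without truncation, so bounded sets have bounded orbits. If $Q$ is equicontinuous in $E$, the last integral tends to zero uniformly on $Q$ as $K\to\infty$. Let $N\to\infty$, and then $K\to\infty$. ∎

## 3. The forced Benjamin–Ono equation

If $q$ solves (ILW), then $u(t,x)=q(t,x+t/h)$ solves
$$\partial_tu=iD|D|u-2uu'+f\tag{3.1}$$
with $f=A_hu$. Here $A_h$ has symbol $i\xi^2(\coth(h\xi)-\operatorname{sgn}\xi)$, and $A_\infty=0$. The derivative of this symbol with respect to $1/h$ has modulus $h^2|\xi|^3/\sinh^2(h\xi)$. Hence
$$\|A_{h_1}-A_{h_2}\|_{H^{-3}\to H^3}\lesssim_{h_0}|h_1^{-1}-h_2^{-1}|,\qquad h_1,h_2\in[h_0,\infty].\tag{3.2}$$

In this section, $u\in C^1_tH^\infty$ is any real solution of (3.1) with real $f\in C_tH^\infty$.

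Let $\Pi$ project onto frequencies $\xi\ge0$. Put $H_+^s=\Pi H^s$, $u_+=\Pi u$, $u_-=u-u_+$ and $T_ug=\Pi(ug)$. On $H^\infty_+$ define
$$L=D-T_u,\qquad P=iD^2-2iK,\qquad K=T_{u_+}D+DT_{u_-}.$$
The Fourier kernel of $K$ is $\min(\xi,\eta)\hat u(\xi-\eta)$ for $\xi,\eta\ge0$. In particular, $P$ is skew-symmetric.

For $\lambda\ge0$, with $\lambda\in2\pi\mathbb Z$ on the circle, let $S_\lambda$ be multiplication by $e^{i\lambda x}$ on $L^2_+$. Then $S_\lambda^*S_\lambda=1$, and $\Pi_\lambda:=1-S_\lambda S_\lambda^*$ projects onto frequencies in $[0,\lambda)$.

**Lemma 4.** *The following hold:*
$$\partial_tL=[P,L]-T_f,\qquad\partial_tu_+=Pu_++f_+,\tag{3.3}$$
$$S_\lambda^*LS_\lambda=L+\lambda,\qquad S_\lambda^*PS_\lambda=P+2i\lambda L+i\lambda^2,\tag{3.4}$$
$$\|P\Pi_\lambda\|=\|\Pi_\lambda P\|\le\lambda^2+\lambda^{3/2}\|u\|.\tag{3.5}$$
*On the circle, $P\Pi_{2\pi}=\Pi_{2\pi}P=0$.*

*Proof.* The part of $[P,L]$ linear in $u$ has kernel
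$$\big(-i(\xi^2-\eta^2)+2i(\xi-\eta)\min(\xi,\eta)\big)\hat u(\xi-\eta)=-i(\xi-\eta)|\xi-\eta|\,\hat u(\xi-\eta).$$
The quadratic part has kernel
$$2i\int_{\zeta\ge0}\big(\min(\xi,\zeta)-\min(\zeta,\eta)\big)\hat u(\xi-\zeta)\hat u(\zeta-\eta)\,dm(\zeta).$$
The bracket vanishes for $\zeta<0$, so we may integrate over all $\zeta$. Symmetrizing under $\zeta\mapsto\xi+\eta-\zeta$ replaces the bracket by $(\xi-\eta)/2$. So the quadratic part is $T_{(u^2)'}$, which proves the first identity in (3.3). The second follows from
$$Ku_+=u_+Du_++D\Pi(u_-u_+)=\tfrac12D\Pi(u^2).$$

For (3.4), replace $(\xi,\eta)$ by $(\xi+\lambda,\eta+\lambda)$ in the kernels. For (3.5), bound $K\Pi_\lambda$ by its Hilbert–Schmidt norm, using $\min(\xi,\eta)\le\lambda$. The last assertion holds because $P1=0$ on the circle. ∎

By Schur's test, $\langle D\rangle^kP\langle D\rangle^{-k}-P$ is bounded on $L^2_+$ for each $k\in\mathbb N$. Galerkin approximation and energy estimates therefore give a unitary propagator $U(t,\tau)$ for $\partial_tg=Pg$, which preserves every $H^k_+$. Write $U(t)=U(t,0)$. By (3.3),
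$$L(t)U(t,\tau)-U(t,\tau)L(\tau)=-\int_\tau^tU(t,t')T_{f(t')}U(t',\tau)\,dt'.\tag{3.6}$$

By (2.1), there is an absolute $c_1>0$ such that $[u]_\kappa\le c_1$ implies
$$\tfrac12(D+\kappa)\le L+\kappa\le\tfrac32(D+\kappa).$$
Suppose that
$$[u(t)]_\kappa\le c_1\quad\text{and}\quad\|f(t)\|_{H^3}\le M\qquad\text{for }0\le t\le T.\tag{3.7}$$
By (3.6), the form $\langle g,(L+\kappa)g\rangle$ changes by $O(MT\|g\|^2)$ along solutions of $\partial_tg=Pg$. This bounds $U(t,\tau)$ on $H^{1/2}_+$. Since $U(t,\tau)^*=U(\tau,t)$, duality gives
$$\|U(t,\tau)\|_{H_+^{\pm1/2}\to H_+^{\pm1/2}}\lesssim_{\kappa,M,T}1,\qquad t,\tau\in[0,T].\tag{3.8}$$

## 4. The difference estimate and well-posedness

**Proposition 5.** *Let $(u_1,f_1)$ and $(u_2,f_2)$ be smooth and satisfy (3.1) and (3.7). For all $N\ge1$ and $t\in[0,T]$,*
$$\|u_1(t)-u_2(t)\|_{H^{-3}}\lesssim_{\kappa,M,T}d(t)+\|u_2(t)_{>N}\|_{H^{-1/2}},$$
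*where*
$$d(t)=N\|u_1(0)-u_2(0)\|_X+\int_0^t\|f_1-f_2\|_{H^3}\,d\tau .$$

*Proof.* Implicit constants depend only on $\kappa,M,T$. For $g\in H_+^\infty$ and operators $B$ on $H_+^\infty$, set
$$\|g\|_{(N)}=\|g\|_{H^{-1/2}}+N^{-1}\|g\|_{H^{1/2}},\qquad\|B\|_*=\sup_{g\ne0}\frac{\|Bg\|_{H^{-1/2}}}{\|g\|_{(N)}} .$$
Put $\nabla B=\partial_tB-P_1B+BP_2$. Duhamel's formula reads
$$B(t)=U_1(t,0)B(0)U_2(0,t)+\int_0^tU_1(t,\tau)\,\nabla B(\tau)\,U_2(\tau,t)\,d\tau .$$
By (3.8), it implies
$$\|B(t)\|_*\lesssim\|B(0)\|_*+\int_0^t\|\nabla B\|_*\,d\tau.\tag{4.1}$$

Define
$$W=U_1(t)U_2(t)^*,\qquad Z=L_1W-WL_2,\qquad y(t)=\int_0^t\|Z\|_*\,d\tau .$$
By (2.1) and (3.8), $y$ is finite. We have $W(0)=1$ and $\nabla W=0$, and (3.3) gives
$$\nabla Z=-T_{f_1-f_2}W+[W,T_{f_2}].\tag{4.2}$$

We use two elementary facts about shifts. First, $S_\theta$ and $S_\theta^*$ have norm at most $\langle\theta\rangle^{1/2}$ on $H^{\pm1/2}_+$. Second,
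$$\|S_\theta^*\|_{H^3_+\to H_+^{1/2}}=\|S_\theta\|_{H_+^{-1/2}\to H_+^{-3}}\le\langle\theta\rangle^{-5/2}.\tag{4.3}$$

*Step 1: $Z$ controls a difference quotient of $W$.* On $\mathbb T$ take $\lambda=2\pi$. On $\mathbb R$ take $0<\lambda\le1$; we will let $\lambda\to0$. Write $S=S_\lambda$ and define $Y$ by
$$\lambda Y=(W-1)-S(W-1)S^*=W-SWS^*-\Pi_\lambda .$$
By (3.4),
$$P_1S=S(P_1+2i\lambda L_1+i\lambda^2)+\Pi_\lambda P_1S,$$
$$S^*P_2=(P_2+2i\lambda L_2+i\lambda^2)S^*+S^*P_2\Pi_\lambda .$$
Together with $\nabla W=0$, these identities give
$$\nabla Y=2iSZS^*+\lambda^{-1}\big(\Pi_\lambda P_1SWS^*-SWS^*P_2\Pi_\lambda+P_1\Pi_\lambda-\Pi_\lambda P_2\big).$$
The last term vanishes on $\mathbb T$. On $\mathbb R$, (3.5) and the inequality $\|B\|_*\le N\|B\|$ show that its $*$-norm is $O(\lambda^{1/2})$ for fixed $u_1,u_2,N$. Since $Y(0)=0$, (4.1) gives
$$\|Y(t)\|_*\lesssim y(t)+o(1),\tag{4.4}$$
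where $o(1)$ is zero on $\mathbb T$ and tends to zero with $\lambda$ on $\mathbb R$.

*Step 2: consequences for $W$.* Since $S^{*j}g\to0$ in $L^2$, telescoping gives
$$(W-1)g=\lambda\sum_{j\ge0}S^jYS^{*j}g .$$
Use (4.3), (4.4) and $\lambda\sum_j\langle j\lambda\rangle^{-2}\lesssim1$, and let $\lambda\to0$ on $\mathbb R$. We obtain
$$\|(W-1)g\|_{H^{-1/2}}\lesssim y\|g\|_{H^3},\qquad\|(W-1)g\|_{H^{-3}}\lesssim y\|g\|_{(N)}.\tag{4.5}$$

Next, $[W,S]=\lambda YS$ and $[S^*,W]=\lambda S^*Y$. For $\eta=k\lambda$ it follows that
$$[W,S_\eta]=\lambda\sum_{j=0}^{k-1}S^jYS^{k-j},\qquad[S_\eta^*,W]=\lambda\sum_{j=0}^{k-1}S^{*(k-j)}YS^{*j}.$$
On $\mathbb R$, fix $\eta>0$, take $\lambda=\eta/k$ and let $k\to\infty$. In both geometries we get
$$\|[W,S_\eta]\|_*+\|[W,S_\eta^*]\|_*\lesssim\langle\eta\rangle^2y .$$
Now
$$T_f=\int_{\eta\ge0}\hat f(\eta)S_\eta\,dm+\int_{\eta>0}\hat f(-\eta)S_\eta^*\,dm,$$
and $\int\langle\eta\rangle^2|\hat f|\,dm\lesssim\|f\|_{H^3}$. Therefore
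$$\|[W,T_f]\|_*\lesssim y\|f\|_{H^3},\qquad\|T_fW\|_*\lesssim\|f\|_{H^3}.\tag{4.6}$$

*Step 3: closing the operator estimate.* We have $Z(0)=-T_{u_1(0)-u_2(0)}$. By (2.1),
$$\|Z(0)\|_*\lesssim N\|u_1(0)-u_2(0)\|_X .$$
Since $y$ is nondecreasing, (4.1), (4.2) and (4.6) give $\|Z(t)\|_*\lesssim d(t)+y(t)$. Gronwall's inequality yields $y(t)\lesssim d(t)$.

*Step 4: recovering the solutions.* Let $r=u_{1,+}-Wu_{2,+}$. By (3.3),
$$\partial_tr=P_1r+(f_1-f_2)_+-(W-1)f_{2,+}.$$
Then (3.8) and the first bound in (4.5) give $\|r(t)\|_{H^{-1/2}}\lesssim d(t)$. Finally, write
$$(u_1-u_2)_+=r+(W-1)(u_{2,+})_{\le N}+(W-1)(u_{2,+})_{>N}.$$
We have $\|(u_{2,+})_{\le N}\|_{(N)}\le3\|u_2\|_{H^{-1/2}}\lesssim1$. So (4.5) bounds the middle term in $H^{-3}$ by $O(d(t))$. The last term is bounded by (3.8). Since $u_1-u_2$ is real, the proposition follows. ∎

**Proof of Theorem 1(b) and (c).** Consider smooth solutions $q_1(t),q_2(t)$ with depths $h_j\ge h_0$ and data in a fixed equicontinuous subset of $X$. By (2.2) and (3.2), the translates $u_j$ satisfy (3.7) with uniform $\kappa$ and $M$. Moreover,
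$$\|f_1-f_2\|_{H^3}\lesssim\|u_1-u_2\|_{H^{-3}}+|h_1^{-1}-h_2^{-1}|.$$
Apply Proposition 5 and Gronwall's inequality. Undoing the translations costs at most $T|h_1^{-1}-h_2^{-1}|\,\|u_2\|_{H^{-2}}$. Thus, uniformly in $N\ge1$,
$$\sup_{[0,T]}\|q_1-q_2\|_{H^{-3}}\lesssim N\|q_1(0)-q_2(0)\|_X+\sup_{[0,T]}\|(q_2)_{>N}\|_{H^{-1/2}}+|h_1^{-1}-h_2^{-1}|.\tag{4.7}$$

Let $h_n\to h\in(0,\infty]$, and let smooth data $q_n(0)$ converge in $E$. By part (a) and (4.7), the solutions are Cauchy in $C([0,T];H^{-3})$. By the equicontinuity in part (a), they are then Cauchy in $C([0,T];E)$. Interlacing two sequences shows that the limit depends only on $h$ and the limiting datum. A diagonal argument shows that this extension is continuous. This proves (b).

For (c), Section 2 shows that a bounded subset of $H^s$ is equicontinuous in $X$ and has orbits bounded in $H^s$. So the middle term of (4.7) is $O(N^{-s-1/2})$. Optimize in $N$, and pass to rough data using (b). ∎

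## 5. Norm inflation: proof of Theorem 2

Constants in this section may depend on $h$, and $N$ is large. Fix $0\le\phi\in C_c^\infty((-\frac12,\frac12))$ with $\int\phi=1$. Set
$$\delta=\tfrac1{16},\qquad a=N^{1-\delta},\qquad\ell=\int_{[a,N]}\frac{dm}{\xi}\simeq\log N,$$
and take
$$q_N=u_0=\frac9\ell N\phi(Nx).$$
On the circle, $x$ ranges over $[-\frac12,\frac12)$. Direct computation gives $\|u_0\|_{X^\gamma}^2\lesssim\ell^{-2}(\log N)^{2\gamma+1}$, which is the claimed bound on the data. Also
$$\|u_0\|_{L^1}\le1,\qquad\|u_0\|\le N^{1/2},\qquad\|xu_0\|\le N^{-1/2}.$$

Let $u$ solve (3.1) with $f=A_hu$ and data $u_0$. Conservation of the $L^2$ norm gives $\|u(t)\|+\|f(t)\|_{H^3}\lesssim N^{1/2}$. In both geometries we now fix $\lambda=2\pi$, and write
$$S=S_\lambda,\qquad\Lambda=D-T_{u_0},\qquad v(\sigma)=e^{i\sigma\Lambda}u_{0,+}.$$
Then $v(\sigma)\in H^\infty_+$ and $\|v(\sigma)\|\le N^{1/2}$.

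Functions $g$ in the range of $\Pi_\lambda$ satisfy $\|g\|_\infty\le\|g\|$ and $\|g'\|_\infty\le\lambda\|g\|$. With (3.5), this gives
$$\|\Lambda\Pi_\lambda\|+\|P(t)\Pi_\lambda\|\lesssim N^{1/2}.\tag{5.1}$$

*Step 1: a very negative eigenvalue.* Let $\hat g=\xi^{-1}1_{[a,N]}$. Then $\langle g,(D+a)g\rangle\le2\ell$, and $\operatorname{Re}g\ge\ell/2$ on the support of $u_0$. Thus
$$\langle g,(\Lambda+a)g\rangle\le2\ell-\tfrac94\ell<0.$$
The operator $T_{u_0}(D+1)^{-1}$ is compact. Hence $\Lambda$ has a lowest eigenvalue $-\kappa<-a$. Let $\psi$ be a corresponding unit eigenvector.

Since $(\Lambda+\kappa)\psi=0$, the form of $\Lambda+\kappa$ takes the same value at $\Pi_\lambda\psi$ and at $SS^*\psi$. Using $u_0\ge0$ and (3.4), we get
$$(\lambda+\kappa)\|\Pi_\lambda\psi\|^2\ge\langle S^*\psi,(\Lambda+\kappa+\lambda)S^*\psi\rangle\ge\lambda\big(1-\|\Pi_\lambda\psi\|^2\big).$$
So $\|\Pi_\lambda\psi\|^2\ge1/\kappa$.

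Put $p=\Pi_\lambda\psi/\|\Pi_\lambda\psi\|$. Since $|p(x)-p(0)|\le\lambda|x|$,
$$\|\Lambda p+p(0)u_{0,+}\|\lesssim1.\tag{5.2}$$
Pairing with $\psi$ gives $|p(0)|\,|\langle\psi,u_{0,+}\rangle|\ge\sqrt\kappa-O(1)$. As $|p(0)|\le1$, we conclude that
$$|p(0)|\,|\langle\psi,u_{0,+}\rangle|^2\ge\kappa/4.\tag{5.3}$$

*Step 2: $\Pi_\lambda v$ is not small on average.* For $b\ge1/\kappa$, let
$$\chi(\sigma)=b^{-1}\max(1-|\sigma|/b,\,0)\,e^{i\kappa\sigma}.$$
Then $\int\chi(\sigma)e^{i\sigma\Lambda}d\sigma=F(b(\Lambda+\kappa))$, where $F(z)=\sin^2(z/2)/(z/2)^2\ge0$ and $F(0)=1$. Therefore
$$\int\chi(\sigma)\langle u_{0,+},v(\sigma)\rangle\,d\sigma\ge|\langle\psi,u_{0,+}\rangle|^2.$$
By (5.2),
$$\partial_\sigma\langle p,v\rangle=-i\,\overline{p(0)}\,\langle u_{0,+},v\rangle+O(N^{1/2}).$$
Integrate this against $\chi$ and integrate by parts. Since $|\chi'|\le2\kappa/b$, (5.3) yields
$$\frac\kappa4\le\frac{2\kappa}b\int_{-b}^b\|\Pi_\lambda v\|\,d\sigma+O(N^{1/2}).$$
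Because $\kappa>N^{1-\delta}$, it follows that
$$\frac1{2b}\int_{-b}^b\|\Pi_\lambda v(\sigma)\|\,d\sigma\ge\frac1{20}\qquad\text{for all }b\ge N^{-1+\delta}.\tag{5.4}$$

*Step 3: upper bounds.* Let $|\sigma|\le2\lambda N^{-1+2\delta}$ and $|t|\le\tau:=N^{-1-\delta}$. By (5.1),
$$\|\Pi_\lambda v(\sigma)\|\lesssim1+|\sigma|N\lesssim N^{2\delta},\qquad\|\Pi_\lambda(U(t)-1)v(\sigma)\|\lesssim\tau N=N^{-\delta}.\tag{5.5}$$
By (3.4),
$$(\partial_\sigma-i\Lambda)(S^*v-v)=i\lambda S^*v+iS^*\Lambda\Pi_\lambda v .$$
The right side has norm $O(N^{1/2+2\delta})$. The initial value $\Pi((e^{-i\lambda x}-1)u_0)$ has norm $O(N^{-1/2})$. Hence
$$\|S^*v(\sigma)-v(\sigma)\|\lesssim N^{-1/2+4\delta}.\tag{5.6}$$

*Step 4: transfer to the solution.* For such a $\sigma$, put
$$w(t)=S^*U(t)v(\sigma)-e^{i\lambda^2t}U(t)v(\sigma+2\lambda t).$$
By (3.4),
$$\partial_tw=(P+2i\lambda L+i\lambda^2)w+S^*P\Pi_\lambda Uv(\sigma)+2i\lambda e^{i\lambda^2t}(LU-U\Lambda)v(\sigma+2\lambda t).$$
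The operator acting on $w$ is skew-symmetric. The first source term has norm $O(N^{1/2+2\delta})$, by (5.1) and (5.5). The second has norm $O(\tau N)$, by (3.6). With (5.6), this gives
$$\|w(t)\|\lesssim N^{-1/2+4\delta}\qquad\text{for }|t|\le\tau .$$

Let $k$ be an integer with $N^{2\delta}\le k\le N^{3\delta}$. Apply the last bound with $\sigma=2\lambda jt$ for $0\le j<k$, and telescope:
$$\big\|S^{*k}U(t)u_{0,+}-e^{ik\lambda^2t}U(t)v(2\lambda kt)\big\|\lesssim N^{-1/2+7\delta}=N^{-\delta}.$$
By (3.3), $\|u_+(t)-U(t)u_{0,+}\|\lesssim\tau N^{1/2}$. Combining these estimates with (5.5),
$$\|\Pi_\lambda S^{*k}u_+(t)\|\ge\|\Pi_\lambda v(2\lambda kt)\|-O(N^{-\delta}).$$
Average over $t$, using (5.4) with $b=2\lambda k\tau$. The Cauchy–Schwarz inequality gives
$$\frac1{2\tau}\int_{-\tau}^\tau\int_{[k\lambda,(k+1)\lambda)}|\hat u(t,\xi)|^2\,dm\,dt\gtrsim1 .$$
Divide by $k$ and sum over $N^{2\delta}\le k\le N^{3\delta}$. This yields
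$$\sup_{|t|\le\tau}\|u(t)\|^2_{H^{-1/2}}\gtrsim\log N .$$
Since $u(t)$ is a translate of $\Phi_t^hq_N$, Theorem 2 follows. ∎

## 6. The shallow-water limit: proof of Theorem 3

We use the following known results.

1. The orbits under (1.1) of a smooth set that is equicontinuous in $H^s$, $-\frac12<s<0$, form an equicontinuous set in $H^s$, uniformly for all sufficiently small $h>0$ [HKV, Theorem 1.2].
2. For a real polynomial $F$ and $\sigma>\frac12$, solutions of $\partial_tp+(p''+F(p))'=0$ in $L^\infty((0,T);H^\sigma(\mathbb R))$ are determined by their data [P].
3. Solutions of mKdV in $C([0,T];H^{1/2}(\mathbb T))$ are determined by their data [KO]; see also [MPV].

By Theorem 1(b), we may assume that the $v_n^0$ are smooth. Interlace the solutions $v_n$ with smooth KdV solutions whose data converge to $v^0$, so that $h_n=0$ for odd $n$. After discarding finitely many terms, the set $\{v_n(t):n\ge1,\ 0\le t\le T\}$ is equicontinuous in $H^s$. Let $\mathcal B\subset H^s$ be an open ball about zero containing its closure.

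*Step 1: the conserved quantity and its gradient.* Let $a(z)=z+\frac12(e^{-2z}-1)$ and $\mu\ge1$. Put $R_h=r_h(D)$, where
$$r_h(\xi)=\big(h^{-2}a(h\xi)+\mu^2\big)^{-1},\qquad r_0(\xi)=(\xi^2+\mu^2)^{-1}.$$
The behaviour of $a$ at $0$ and $\pm\infty$ shows that
$$\frac1{a(z)}+\frac{|za'(z)|}{a(z)^2}\lesssim\frac{1+|z|}{z^2}.$$
Thus, for $0\le h\le1/\mu$,
$$\langle\xi\rangle r_h\lesssim\mu^{-1},\qquad r_h+|\xi r_h'|\lesssim\frac{1+h|\xi|}{\xi^2}.$$
Since $r_h\to r_0$ in $C^1_{\rm loc}$, it follows that
$$\sup_\xi\,\langle\xi\rangle\big(|r_h-r_0|+|(\xi r_h-\xi r_0)'|\big)\to0\qquad\text{as }h\to0.\tag{6.1}$$

Let $J=\langle D\rangle^{1/2}$. By (2.1), we can fix $\mu$ so large that
$$\|JR_hJ\|\,\|J^{-1}vJ^{-1}\|_{HS}\le\tfrac1{10}\qquad\text{for }v\in\mathcal B,\ 0\le h\le1/\mu.\tag{6.2}$$
Define $\alpha_h$ and its gradient $g_h$ on $\mathcal B$ by the geometrically convergent series
$$\alpha_h(v)=\sum_{j\ge2}\tfrac1j\operatorname{tr}\{(R_hv)^j\},\qquad\int\phi\,g_h(v)\,dx=\sum_{j\ge1}\operatorname{tr}\{R_h\phi(R_hv)^j\}.$$
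For rough $v$, the traces are taken after conjugation by $J$. We have $\|g_h(v)\|\lesssim1$. By translation covariance and the Leibniz rule, $g_h(v)$ is smooth when $v$ is.

The quantity $\alpha_h$ is conserved by smooth solutions of (1.1). For $h>0$ this is [HKV, Proposition 4.1] with $\kappa=h\mu^2$; for $h=0$ it is proved in [KVZ]. Thus every smooth $v\in\mathcal B$ satisfies
$$\int g_h(v)\big(i\omega_h(D)v-6vv'\big)dx=0 .$$
Differentiate this identity in $v$ and use the symmetry of the Hessian of $\alpha_h$. Along smooth solutions in $\mathcal B$, we obtain
$$\partial_tg_h=i\omega_h(D)g_h-6vg_h'.\tag{6.3}$$

To control the last term, we use the identity
$$\int\phi\,v\,g_h'\,dx=\sum_{j\ge1}\operatorname{tr}\big\{[\phi,\partial_xR_h]\,v(R_hv)^j\big\}\tag{6.4}$$
and the commutator bound
$$\|J[\phi,k(D)]J\|\lesssim\|\phi\|_{H^3}\sup_\xi\,\langle\xi\rangle|k'(\xi)|.\tag{6.5}$$
For (6.5), the mean value theorem bounds the Fourier kernel by $\langle\xi-\eta\rangle^2|\hat\phi(\xi-\eta)|$ times the stated supremum, and Schur's test applies.

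For (6.4), write the left side as $-\int(\phi v)'g_h$, substitute $(\phi v)'=[\partial_x,\phi v]$, and cycle the trace. To justify this, first multiply $r_h$ by a smooth cutoff at frequency $K$. Then let $K\to\infty$ by dominated convergence in Fourier variables, using the kernel bounds behind (2.1) and (6.5).

Now telescope each term of the three series, using (6.1), (6.2) and (6.5). Uniformly for smooth $v\in\mathcal B$,
$$|\alpha_h(v)-\alpha_0(v)|+\|g_h(v)-g_0(v)\|+\|v\,(g_h(v)-g_0(v))'\|_{H^{-3}}\to0\quad\text{as }h\to0.\tag{6.6}$$

Put $\rho=\int r_0\,dm$ and $G_n=\rho+g_0(v_n)$. Since $|\omega_h(\xi)-\xi^3|\lesssim h^2|\xi|^5$, (6.3) and (6.6) give
$$G_n(t)-G_n(0)+\int_0^t\big(G_n'''+6v_nG_n'\big)d\tau\to0\quad\text{in }C([0,T];H^{-5}).\tag{6.7}$$

*Step 2: the diagonal Green's function.* For smooth $v\in\mathcal B$, the function $G=\rho+g_0(v)$ is the diagonal of the Green's function of $-\partial_x^2+\mu^2-v$ on $\mathcal M$. With $V=R_0^{1/2}vR_0^{1/2}$,
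$$G(x)=\langle R_0^{1/2}\delta_x,(1-V)^{-1}R_0^{1/2}\delta_x\rangle .$$
Hence $\rho/2\le G\le2\rho$. A direct computation gives
$$\|R_0^{1/2}\phi R_0^{1/2}\|_{HS}\simeq_\mu\|\phi\|_{H^{-1}},\tag{6.8}$$
so $g_0:\mathcal B\to H^1$ is bounded and continuous.

By Sturm–Liouville theory, $G=c\,\psi_+\psi_-$, where $\psi_\pm$ are positive solutions of $\psi''=(\mu^2-v)\psi$ with $\psi_+'\psi_--\psi_+\psi_-'=1$.

- On $\mathbb R$, these are the Weyl solutions, $c=1$, and $\rho=1/(2\mu)$.
- On $\mathbb T$, they are Floquet solutions with multipliers $e^{\pm\theta}$, where $\theta>0$. Periodizing the Green's function on the line gives $c=\coth(\theta/2)$. Since $1/(\psi_+\psi_-)=(\log(\psi_+/\psi_-))'$, we have $\int_{\mathbb T}G^{-1}=2\theta\tanh(\theta/2)$. So $c$ is a continuous function of $\int_{\mathbb T}G^{-1}$.

In both cases, differentiation gives
$$2GG''-(G')^2+c^2=4(\mu^2-v)G^2,\qquad G'''=4(\mu^2-v)G'-2v'G.\tag{6.9}$$
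Since $L^1\subset H^{-3/4}$, the first identity bounds $G''$ in $H^{-3/4}$. So $G'$ is bounded in $H^{1/4}\subset L^4$. Using the identity once more, $G-\rho$ is bounded in $H^{s+2}$, uniformly in $v$.

*Step 3: identifying the limit.* Fix $\frac32<\sigma<s+2$. By (6.7), the Arzelà–Ascoli theorem and interpolation, every subsequence has a further subsequence along which
$$G_n\to G\quad\text{in }C([0,T];H^\sigma_{\rm loc}).$$
The constants $c_n(t)$ then converge uniformly to some $c(t)$. By (6.9), $v_n$ converges to some $v$ in $C([0,T];H_{\rm loc}^{\sigma-2})$.

Because $\sigma>\frac32$, all the products in (6.7) and (6.9) pass to the limit. Thus $v\in L_t^\infty H^s$, $G-\rho\in L_t^\infty H^{s+2}$, the identities (6.9) hold, and
$$\partial_tG=2v'G-(2v+4\mu^2)G'\in L_t^\infty H^{s-1}.$$
By interpolation, $G-\rho\in C_tH^\sigma$. Multiplication by $H^\sigma$ functions is bounded on $H^{s-1}$, so the chain rule is valid. It gives
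$$\partial_t\log G=2v'-(2v+4\mu^2)\frac{G'}G,\qquad\partial_t\frac1G=-\Big(\frac{2v+4\mu^2}G\Big)'.$$
On $\mathbb T$, the second equation shows that $\int G^{-1}$ is conserved. So $c$ is independent of $t$ in both geometries.

Put $w=(G'+c)/(2G)$. By (6.9),
$$v=\mu^2-w'-w^2 .$$
The two evolution equations above then give
$$\partial_tw=\big(v'-(2v+4\mu^2)w\big)'=\big(-w''+2w^3-6\mu^2w\big)'.$$
On $\mathbb R$, the function $p=w-\mu\in C_tH^{\sigma-1}$ solves
$$\partial_tp+(p''-2p^3-6\mu p^2)'=0 .$$
On $\mathbb T$, the function $w(t,x+6\mu^2t)\in C_tH^{\sigma-1}$ solves mKdV.

The datum $w(0)$ is determined by $G(0)=\rho+g_0(v^0)$. Since $\sigma-1>\frac12$, results 2 and 3 show that $w$, and hence $v$, does not depend on the subsequence. Considering odd $n$ identifies $v$ as the KdV solution with data $v^0$. Thus the whole sequence converges to this solution in $C([0,T];H^{-1}_{\rm loc})$.

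*Step 4: strong convergence.* By (6.2) and (6.8), $\alpha_0$ is uniformly convex on $\mathcal B$ with respect to the $H^{-1}$ norm:
$$d^2\alpha_0(\phi,\phi)=\big\|(1-V)^{-1/2}R_0^{1/2}\phi R_0^{1/2}(1-V)^{-1/2}\big\|_{HS}^2\gtrsim\|\phi\|^2_{H^{-1}}.$$
Therefore
$$\|v_n(t)-v(t)\|_{H^{-1}}^2\lesssim\alpha_0(v_n(t))-\alpha_0(v(t))-\int g_0(v(t))\big(v_n(t)-v(t)\big)dx .$$
By (6.6) and conservation,
$$\alpha_0(v_n(t))=\alpha_{h_n}(v_n^0)+o(1)=\alpha_0(v(t))+o(1),$$
uniformly in $t$. The integral also tends to zero uniformly. Indeed, $v_n-v$ is bounded in $H^{-1}$ and tends to zero locally by Step 3, while $\{g_0(v(t)):0\le t\le T\}$ is compact in $H^1$.

So $v_n\to v$ in $C([0,T];H^{-1})$. Equicontinuity upgrades this to convergence in $C([0,T];H^s)$. ∎
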